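\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[hmargin=2cm,vmargin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{hypP}{Hypothesis (P)}
\numberwithin{equation}{section}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\HH{\mathbb{H}}
\def\QQ{\mathbb{Q}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\Qbar{\overline{\mathbb{Q}}}
\def\cP{\mathcal{P}}
\def\cG{\mathcal{G}}
\def\SL{\mathrm{SL}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Independence of points on modular curves]{Linear independence of points on modular curves and values of harmonic weak Maass forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

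\begin{abstract}
We prove that any $cN/(\log N)^4$ distinct non-cuspidal points of $X_0(N)$ are linearly independent in its Jacobian, where $c>0$ is an absolute constant. The level, the points and the coefficients of a relation are all unrestricted, and the number of points is optimal up to the logarithmic factor. We deduce a Schneider-Siegel theorem for linear combinations of values of harmonic weak Maass forms of weight $0$, at every large level. For prime level, assuming the period conjecture for $1$-motives, the singular values of a single such form are algebraically independent in the same range. The main tool is a theorem on torsion divisors with arbitrary multiplicities on a $p$-adic curve of large gonality.
\end{abstract}

\maketitle

\section{Introduction}

By theorems of Kronecker, Weber, Schneider and Siegel, the value of the modular function $j$ at an algebraic point $\tau$ of the upper half plane $\HH$ is algebraic exactly when $\tau$ is a CM point. Choi and Lim \cite{CL} asked what happens for a harmonic weak Maass form $f$ of weight $0$ on $\Gamma_0(N)$ with algebraic principal part. Write $Q_\tau$ for the image of $\tau$ on $X_0(N)$. For prime $N$, algebraic $\tau$ and suitably non-degenerate $f$, they showed that the sums $f(T_m.Q_\tau)$ over Hecke orbits can all be algebraic only if $Q_\tau-Q_{i\infty}$ has finite order in the Jacobian $J_0(N)$. They then excluded this possibility by the following theorem \cite{Ba}, which had been conjectured by Coleman, Kaskel and Ribet \cite{CKR}.

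\begin{thmA}[Baker]
If $N\geq 23$ is a prime other than $23$, $29$, $31$, $41$, $47$, $59$, $71$, then $Q_\tau-Q_{i\infty}$ has infinite order in $J_0(N)$ for every $\tau\in\HH$.
\end{thmA}

In the same way, relations among values at several points are governed by relations
\begin{equation}\label{relation}
n_1(Q_{\tau_1}-Q_{i\infty})+\cdots+n_s(Q_{\tau_s}-Q_{i\infty})=0\quad\text{in } J_0(N)(\CC)\otimes\QQ,
\end{equation}
that is, by modular functions with few zeros and poles. If zeros are counted with multiplicity, there is a well-known lower bound \cite{Ab}. Put $\psi(N):=[\SL_2(\ZZ):\Gamma_0(N)]$.

\begin{thmB}[Abramovich]
A non-constant rational function on $X_0(N)$ has degree at least $7\psi(N)/800$.
\end{thmB}

This does not exclude (\ref{relation}), even for $s=1$, because the multiplicities there are unbounded. Our main result is that Theorem B remains true, up to a logarithmic factor, when zeros and poles are counted \emph{without} multiplicity. The only exceptions are the modular units, whose zeros and poles are cusps.

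\begin{dfn}
For $N\geq2$, let $p$ be the smallest prime not dividing $N$, and put
\[
s(N):=\frac{\psi(N)}{30000\,p^3\log\psi(N)}.
\]
\end{dfn}

Since $p=O(\log N)$, we have $s(N)\gg N/(\log N)^4$. For odd $N$ we have $s(N)\gg N/\log N$.

\begin{thm}\label{main0}
Let $N\geq2$, and let $\tau_1,\dots,\tau_s\in\HH$ be pairwise inequivalent under $\Gamma_0(N)$, with $s\leq s(N)$. Then the classes of the divisors $Q_{\tau_i}-Q_{i\infty}$ are linearly independent in $J_0(N)(\CC)\otimes\QQ$. Equivalently, a non-zero rational function on $X_0(N)$ which is not a modular unit has more than $s(N)$ distinct zeros and poles on $Y_0(N)$.
\end{thm}

\begin{rmk}
The function $j-j(\tau)$ has at most $\psi(N)$ zeros on $X_0(N)$. So the range in Theorem \ref{main0} is optimal up to a factor $O((\log N)^4)$, even for CM points. The case $s=1$ extends Theorem A to all large levels, prime or not, though our constant is too large to recover it for small primes.
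\end{rmk}

Independence of CM points has been studied by Rosen and Silverman \cite{RS}, Buium and Poonen \cite{BP}, and Pila and Tsimerman \cite{PT}. They treat the harder problem of a single elliptic quotient of $J_0(N)$, and need conditions such as large class number or discriminant. The Zilber-Pink conjecture, whose abelian case is announced in \cite{OA1}, confines relations such as (\ref{relation}) to a proper closed subset of $X_0(N)^s$ when $s$ is small. Theorem \ref{main0} says that among distinct non-cuspidal points there are no relations at all.

We return to harmonic weak Maass forms. For $m\geq1$, let $j_{N,m}$ be the form of weight $0$ on $\Gamma_0(N)$ which equals $q^{-m}+o(1)$ at $i\infty$ and is bounded at the other cusps, where $q:=e^{2\pi iz}$. Thus $j_{1,1}=j-744$, and $j_{N,m}(\tau)=j_{N,1}(T_m.Q_\tau)$ for $m$ prime to $N$.

\begin{thm}\label{main1}
Let $N$ and $\tau_1,\dots,\tau_s$ be as in Theorem \ref{main0}. Let $c_1,\dots,c_s$ be real algebraic numbers, not all zero. Then
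\[
c_1j_{N,m}(\tau_1)+\cdots+c_sj_{N,m}(\tau_s)
\]
is transcendental for infinitely many $m$. If $N$ is prime, infinitely many of these $m$ are prime to $N$.
\end{thm}

Our only conditional result uses a case of Grothendieck's period conjecture for $1$-motives, stated as Hypothesis (P) in Section \ref{Proofs}. A general period theorem has recently been announced \cite{OA2}. We know it only through its use in \cite{Xi} and have not checked it, so we keep (P) as a hypothesis.

\begin{thm}\label{main2}
Assume Hypothesis (P), and let $N$ be prime. Let $f$ be a $\Qbar$-linear combination of the $j_{N,m}$ such that $\xi_0(f)$ is orthogonal to no newform in $S_2(\Gamma_0(N))$, for example $f=j_{N,1}$. Let $\tau_1,\dots,\tau_s$ be as in Theorem \ref{main0}, and suppose that every $j(\tau_i)$ is algebraic. Then $f(\tau_1),\dots,f(\tau_s)$ are algebraically independent.
\end{thm}

We do not settle whether a single value $f(\tau)$ is transcendental at every algebraic non-CM point $\tau$.

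Theorem \ref{main0} rests on a result about arbitrary curves. Let $p$ be any prime, $k:=\overline{\FF}_p$, $W$ the ring of Witt vectors of $k$, and $K$ its field of fractions.

\begin{thm}\label{local}
Let $X$ be a smooth projective curve over $W$ with geometrically connected fibers, and let $\gamma$ be the gonality of $X_k$. Let $D\neq0$ be a divisor on $X_{\overline K}$, supported on $r$ points, which has degree zero on every residue disc. If
\[
\gamma>161\,(p+1)\,r\,\lceil\log_2r\rceil,
\]
then $D$ has infinite order in the Jacobian.
\end{thm}

Applied to $\sigma D-D$ for $\sigma\in\mathrm{Gal}(\overline K/K)$, this shows that every torsion divisor with small enough support is unramified. For a single point and a rational base point, results of this kind are due to Coleman \cite{Co2}, Tamagawa \cite{Ta} and Hoshi \cite{Ho}. The new difficulty is that the multiplicities of $D$ may be divisible by very different powers of $p$. We use Coleman's $p$-adic integrals \cite{Co1} and an argument modeled on Dwork's integrality criterion \cite{Dw}. The final obstruction lives modulo $p^2$, as in Buium's work \cite{Bu}. The idea of combining the Eichler-Shimura relation with gonality comes from \cite{CKR} and \cite{Ba}.

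Section \ref{Preliminaries} collects what we need about harmonic weak Maass forms, differentials of the third kind, and the reduction of $X_0(N)$. Theorem \ref{local} is proved in Section \ref{Discs}, and the other three theorems in Section \ref{Proofs}.

\section{Preliminaries}\label{Preliminaries}

\subsection{Harmonic weak Maass forms}
The forms in this paper are harmonic functions on $X_0(N)\setminus\{Q_{i\infty}\}$ which differ from a polynomial in $q^{-1}$ by $o(1)$ at $i\infty$. On a compact Riemann surface such a function exists, and is unique, for each polynomial. The form $\xi_0(f):=2i\,\overline{\partial f/\partial\bar z}$ lies in $S_2(\Gamma_0(N))$.

For $Q_\tau\neq Q_{i\infty}$, let $\Phi_\tau$ be the canonical differential of the third kind for $Q_{i\infty}-Q_\tau$. It has residue $1$ at $Q_{i\infty}$, residue $-1$ at $Q_\tau$, and purely imaginary periods. So $\Phi_\tau=\partial h$ for a real harmonic function $h$ with logarithmic singularities. The following duality is known (see \cite{BKLOR} and \cite{CL}).

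\begin{lem}\label{duality}
We have $\Phi_\tau=\big(1+\sum_{m\geq1}j_{N,m}(\tau)q^m\big)\,dq/q$.
\end{lem}

\begin{proof}
Let $f=j_{N,m}$. The form $\bar\partial f$ is antiholomorphic on $X_0(N)$, so $d(f\Phi_\tau)=\bar\partial f\wedge\partial h=-d(h\,\bar\partial f)$ has integral zero. By Stokes' theorem, the coefficient of $q^m\,dq/q$ in $\Phi_\tau$ equals $f(\tau)$.
\end{proof}

Stokes' theorem also shows that the Petersson product of a cusp form $g$ with $\xi_0(j_{N,1})$ is a non-zero constant times the first Fourier coefficient of $g$. Thus $j_{N,1}$ satisfies the assumption of Theorem \ref{main2}.

\subsection{Differentials of the third kind}
We use W\"ustholz's analytic subgroup theorem in the following form.

\begin{thm}\cite{Wu}, \cite[Theorem 6.2]{HW}\label{AST}
Let $\cG$ be a connected commutative algebraic group over $\Qbar$, and let $u\in\Lie\cG_\CC$ satisfy $\exp(u)\in\cG(\Qbar)$. Then the smallest subspace of $\Lie\cG_\CC$ which is defined over $\Qbar$ and contains $u$ is the Lie algebra of a connected algebraic subgroup.
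\end{thm}

For integral residues, the next proposition is Scholl's theorem \cite{Sc}, which was applied to harmonic weak Maass forms in \cite{BO} and \cite{CL}.

\begin{prop}\label{scholl}
Let $S\subset X_0(N)(\Qbar)$ be finite. Let $\Phi$ be a differential defined over $\Qbar$, with at most simple poles in $S$ and no other poles. If all periods of $\Phi$ on $X_0(N)\setminus S$ are purely imaginary, then $\Phi$ is a linear combination of forms $du/u$, where each $u$ is a rational function with divisor supported on $S$.
\end{prop}

\begin{proof}
Let $\cG$ be the generalized Jacobian for the modulus $S$, and $\overline\cG$ its complex conjugate. The differential $\Phi$ is the pull-back of an invariant differential on $\cG$, which we view as a linear form $\varphi$ on $\Lie\cG$. The linear form $\varphi+\overline\varphi$ on $\Lie(\cG\times\overline\cG)$ is defined over $\Qbar$, and it vanishes at $(\ell,\overline\ell)$ for every period $\ell$ of $\cG$. By Theorem \ref{AST}, there is a connected algebraic subgroup $\mathcal H$ whose Lie algebra contains all these vectors and is killed by $\varphi+\overline\varphi$.

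The images of the vectors $(\ell,\overline\ell)$ span $\Lie(J_0(N)\times\overline{J_0(N)})$ over $\CC$. Hence $(\cG\times\overline\cG)/\mathcal H$ is a torus. So $\varphi+\overline\varphi$, and therefore its restriction $\varphi$, is a linear combination of logarithmic differentials of characters. A character of $\cG$ pulls back to a unit on $X_0(N)\setminus S$.
\end{proof}

\subsection{Reduction of $X_0(N)$ modulo $p$}
Let $p\nmid N$. Then $X_0(N)$ has good reduction at $p$. By the Eichler-Shimura congruence \cite{DR}, the correspondence $T_p$ reduces to the sum of the graph of Frobenius and its transpose. Fix an embedding $\Qbar\subset\overline K$, and an element $\sigma$ of the decomposition group which induces $a\mapsto a^p$ on $k$. Then, for $P\in X_0(N)(\Qbar)$,
\begin{equation}\label{ES}
T_p.P-\sigma P-p\,\sigma^{-1}P\quad\text{has degree zero on every residue disc.}
\end{equation}

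\begin{lem}\label{gonality}
The gonality of $X_0(N)$ over $k$ is at least $\dfrac{(p-1)\psi(N)}{12(p^2+1)}$.
\end{lem}

\begin{proof}
By Ogg's count of supersingular points \cite{Og}, the curve has at least $(p-1)\psi(N)/12$ points over $\FF_{p^2}$. Let $u$ be a function of degree $d\geq1$ over $k$. After a M\"obius transformation, $u$ has no pole at these points. Let $u'$ be the conjugate of $u$ under the automorphism $a\mapsto a^{p^2}$ of $k$. Then $u^{p^2}-u'$ vanishes at all these points and has degree at most $(p^2+1)d$. It is non-zero, since its two terms have different degrees.
\end{proof}

\begin{lem}\label{tree}
Let $D$ be a divisor on $Y_0(N)_{\Qbar}$ with $T_p.D=\sigma D+p\,\sigma^{-1}D$. Then $D=0$.
\end{lem}

\begin{proof}
The union $S$ of the supports of the divisors $\sigma^iD$ is finite, and every $T_p.\sigma^iD$ is supported on $S$. Suppose that $S$ contains a point, with underlying elliptic curve $E_0$. For $E$ related to $E_0$ by an isogeny of $p$-power degree, define $\nu(E)$ as follows. If $E_0$ has no complex multiplication, $p^{\nu(E)}$ is the degree of a cyclic isogeny $E_0\to E$. Otherwise, $p^{\nu(E)}$ is the $p$-part of the conductor of $\mathrm{End}(E)$. In both cases, each $E$ has a $p$-isogeny which raises $\nu$ by one. If $\nu(E)\geq1$, then exactly one subgroup of order $p$ gives a quotient with smaller $\nu$, and all others raise $\nu$ (see \cite[Proposition 23]{Ko} for the CM case).

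Choose $P\in S$ in this isogeny class with $\nu$ maximal, and $P^+$ in $T_p.P$ with larger $\nu$. Then $P^+\notin S$. If $P^+$ occurs in $T_p.Q$ with $Q\in S$, then $Q$ occurs in $T_p.P^+$ by the dual isogeny, and so $Q=P$. Hence $P^+$ occurs in $T_p.\sigma^iD$ whenever $P$ occurs in $\sigma^iD$. This is a contradiction.
\end{proof}

\section{Torsion divisors in residue discs}\label{Discs}

In this section we prove Theorem \ref{local}. We expand the coordinates of the points of $D$ in a uniformizer $\varpi$ and replace $\varpi$ by a variable $x$. If $D$ is torsion, suitable abelian integrals over this moving divisor vanish to high order at $x=\varpi$, so their first Taylor coefficients are small. An integrality criterion then shows that certain sums of multiplicities are divisible by a higher power of $p$ than their greatest common divisor, which is absurd.

\subsection{Principal parts}
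Normalize $|p|=p^{-1}$, and put $R:=W[[x]]$, $V:=H^0(X,\Omega^1_{X/W})$ and $H:=H^1(X,\mathcal O_X)$. The $W$-modules $V$ and $H$ are free and dual to each other. Let $\Sigma\subset X(k)$ be finite. For each $y\in\Sigma$, choose $t=t_y\in\mathcal O_{X,y}$ such that $p$ and $t$ generate the maximal ideal. Put
\[
\cP:=\bigoplus_{y\in\Sigma}t^{-1}W[t^{-1}],\qquad \Omega_R:=\bigoplus_{y\in\Sigma}R[[t]]\,dt .
\]
We give $\cP_K:=\cP\otimes K$ and $H_K:=H\otimes K$ the norms with unit balls $\cP$ and $H$. A series in $x$ is \emph{integral} if its coefficients have norm at most $1$.

Products, $\log$ and $\exp$ of elements of $1+x\cP_K[[x]]$ or $x\cP_K[[x]]$ are taken componentwise in $K[t^{-1}][[x]]$. The product of $\theta\in\cP_K[[x]]$ with a family of polynomials in $R[t]$ means the principal part of the product. For $\eta\in\Omega_R$, put
\[
\theta(\eta):=\sum_{y\in\Sigma}\Res_{t=0}\theta_y\eta_y\in K[[x]].
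\]
Restricting this functional to $V$ gives a class $[\theta]\in H_K[[x]]$. By Serre duality, this is the usual cohomology class of a principal part, up to sign.

A \emph{modulus} is a family $F=(F_y)$ of monic polynomials in $R[t]$, each congruent to a power of $t$ modulo $x$. Put $\deg F:=\sum_y\deg F_y$. The residue pairing identifies the elements of $\cP_K[[x]]$ killed by $F$ with the $R$-linear maps from the free module $\Omega_R/F\Omega_R$ to $K[[x]]$.

The gonality enters only through the following restatement of its definition:
\begin{equation}\label{inject}
\text{a non-zero principal part on $X_k$ of total order less than $\gamma$ has non-zero class in $H/pH$.}
\end{equation}
By duality and Nakayama's lemma, it follows that
\begin{equation}\label{jets}
V\otimes_WR\longrightarrow\Omega_R/F\Omega_R\quad\text{is surjective if }\deg F<\gamma .
\end{equation}

\begin{lem}\label{growth}
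Let $w\in1+x\cP[[x]]$, and write $[\log w]=\sum_{j\geq1}\nu_jx^j$. If $\nu_j\in pH$ for all $j<n$, then $\nu_j\in H$ for all $j<pn$.
\end{lem}

\begin{proof}
We work modulo $x^{pn}$, with the sheaves of groups $\mathcal U_m:=1+x^m\mathcal O_X[x]$ on $X$. Let $O$ be the union of the sections $t_y=0$. Then $w$ defines a global section of $(1+x\mathcal O_X(*O)[x])/\mathcal U_1$, and hence a class $c\in H^1(X,\mathcal U_1)$. The logarithm induces a homomorphism $H^1(X,\mathcal U_1)\to xH_K[x]$. It commutes with connecting maps, so it sends $c$ to $\pm[\log w]$.

Since $p^j/j!\in W$, the map $a\mapsto\exp(pa)$ is a homomorphism $x\mathcal O_X[x]\to\mathcal U_1$. So every element of $pxH[x]$ is the logarithm of a class. After changing $c$ by such a class, we may assume that $\log c\equiv0\pmod{x^n}$.

Suppose that $c$ comes from $H^1(X,\mathcal U_m)$ with $m<n$. The image of such a lift in $H^1(X,\mathcal U_m/\mathcal U_{m+1})=H$ is the coefficient of $x^m$ in $\log c$, and so it vanishes. Thus $c$ comes from $H^1(X,\mathcal U_{m+1})$, and by induction from $H^1(X,\mathcal U_n)$. On $\mathcal U_n$, the logarithm modulo $x^{pn}$ involves only the denominators $1,\dots,p-1$.
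\end{proof}

Let $\phi$ be the map which is the Frobenius automorphism on $K$ and sends $x$ to $x^p$ and $t$ to $t^p$. Put
\[
\delta(\theta):=\theta-p^{-1}\phi(\theta).
\]
If $w\in1+x\cP[[x]]$, then $w^p/\phi(w)\equiv1\pmod p$, and so $\delta(\log w)$ is integral. Dwork's criterion is the converse. The next proposition says that on a curve of large gonality, the terms of low pole order in that criterion can be checked in cohomology instead.

\begin{prop}\label{dwork}
Let $\beta\in x\cP_K[[x]]$, and let $F$ be a modulus with $\deg F<\gamma$. Suppose that $p^{-1}[\beta]$ and $F\delta(\beta)$ are integral modulo $x^{n+1}$. Then $\exp\beta$ and $\partial\beta/\partial t$ are integral modulo $x^{n+1}$.
\end{prop}

\begin{proof}
Suppose that the first non-integral term of $\exp\beta$ is $\theta x^m$, with $m\leq n$. Let $w$ be the sum of the preceding terms. Then
\[
\beta\equiv\log w+\theta x^m,\qquad\delta(\beta)\equiv\delta(\log w)+\theta x^m\pmod{x^{m+1}}.
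\]
The first congruence and Lemma \ref{growth} give $[\theta]\in H$. The second shows that $t^{\deg F_y}\theta_y$ has integral principal part for every $y$. Let $p^a>1$ be the norm of $\theta$. The reduction of $p^a\theta$ modulo $p$ is then a non-zero principal part, of total order at most $\deg F$, whose class is zero. This contradicts (\ref{inject}). So $\exp\beta$ is integral modulo $x^{n+1}$, and so is its logarithmic derivative $\partial\beta/\partial t$.
\end{proof}

\subsection{Deformation of a divisor}
Let $D=\sum_{P\in S}n_PP$ be as in Theorem \ref{local}, with $\#S=r\geq2$, and let $\Sigma$ be the reduction of $S$. Put $M:=160\lceil\log_2r\rceil$. Then
\begin{equation}\label{M}
(p+1)(M+1)r<\gamma,\qquad(M+9)r<2^{(M-2)/16}.
\end{equation}
For the second inequality, note that $169\,l\,2^l<2^{10l-1/8}$ for all $l\geq1$.

Choose a finite extension $L/K$ over which the points of $S$ are rational, of degree $e$ divisible by $8$. It is totally ramified. Let $\varpi$ be a uniformizer of $L$. For $P\in S$, write $t(P)=\sum_{j\geq1}a_j\varpi^j$ with Teichm\"uller representatives $a_j$, and put
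\[
t_P:=\sum_{j\geq1}a_jx^j\in xR .
\]
For distinct $P,Q$ in one residue disc, $t_P-t_Q$ is $x^{d(P,Q)}$ times a unit of $R$, with $d(P,Q)\geq1$. Put $d(P,P):=\infty$. Let $\Pi$ be the modulus of degree $r$ with $\Pi_y:=\prod_P(t-t_P)$, where $P$ runs over the points of $S$ reducing to $y$.

For $d\geq1$, call the classes of the relation $d(P,Q)\geq d$ in a residue disc \emph{$d$-clusters}. Fix a total order on $S$. Let $S'$ be the set of points which are not the first in their residue disc. For $P\in S'$, there is a unique $d_P\geq1$ such that $P$ is the first point of its $(d_P+1)$-cluster $C_P$, but not of its $d_P$-cluster. Let $P'$ be the first point of the latter, and put
\[
m_P:=\sum_{Q\in C_P}n_Q,\qquad v_P:=\sum_Q\min\big(d_P,d(P,Q)\big)\leq rd_P,
\]
where the second sum runs over the points of $S$ in the residue disc of $P$. Then
\begin{equation}\label{edges}
D=\sum_{P\in S'}m_P(P-P').
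\end{equation}
Indeed, let $D_d$ be obtained from $D$ by moving each point to the first point of its $d$-cluster. Then $D_1=0$, $D_d=D$ for large $d$, and $D_{d+1}-D_d$ is the part of (\ref{edges}) with $d_P=d$.

For $P\in S'$, define an element of $x\cP_K[[x]]$, concentrated at the reduction of $P$, by
\[
\lambda_P:=\log\frac{1-t_{P'}/t}{1-t_P/t},\qquad\text{so that}\qquad\lambda_P(\eta)=\int_{t_{P'}}^{t_P}\eta .
\]
Put $\lambda:=\sum_{P\in S'}m_P\lambda_P$. By (\ref{edges}), we have $\lambda(\eta)=\sum_{P\in S}n_P\int_0^{t_P}\eta$.

Call $P\in S'$ \emph{shallow} if $v_P\leq e/8$, and \emph{deep} otherwise. Put
\[
\rho:=|\varpi|^{1/2}=p^{-1/(2e)},\qquad\Big\|\sum_ja_jx^j\Big\|:=\sup_j|a_j|\rho^j .
\]

\begin{lem}\label{estimates}
Let $P\in S'$, and let $a\geq1$ be an integer.
\begin{enumerate}
\item We have $\Pi^a\lambda_P\equiv0\pmod{x^{av_P+1}}$.
\item If $P$ is deep and $\eta\in\Pi^M\Omega_R$, then $\|\lambda_P(\eta)\|<|\varpi|^{v_P}$.
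\item There is $G\in\bigoplus_yR[t]$ with $dG\in\Pi^{a-1}\Omega_R$ and $\lambda(dG)=m_Px^{av_P}$.
\item We have $\phi(\Pi)^2\,\delta(\lambda_P)\in p\cP[[x]]$.
\end{enumerate}
\end{lem}

\begin{proof}
We work in the residue disc of $P$, write $d=d_P$, and substitute $t=t_P+x^dU$. Then $\Pi=x^{v_P}\Pi_P(U)$, with $\Pi_P\in R[U]$ of degree at most $r$.

(1), (2) Write $\eta=\Pi^a\sum_{j\geq1}h_j(t-t_P)^{j-1}dt$ with $h_j\in R$, and put $u:=(t_{P'}-t_P)/x^d\in R$. Then
\[
\lambda_P(\eta)=\sum_{j\geq1}h_j\,x^{av_P+jd}\int_u^0\Pi_P(U)^aU^{j-1}\,dU .
\]
This proves (1). The denominators in the last integral are at most $ar+j$. If $P$ is deep, then $\rho^{v_P}<2^{-1/16}$ and $\rho^d<2^{-1/(16r)}$. Since $j\,2^{-j/(16r)}\leq9r$ for all $j$, we obtain for $a=M$
\[
\|\lambda_P(\eta)\|\leq(M+9)r\rho^{Mv_P}\leq(M+9)r\,2^{-(M-2)/16}\,|\varpi|^{v_P}.
\]
Now (2) follows from (\ref{M}).

(3) Let $F_1$ be the product of the $(t-t_Q)^a$ over $Q\in C_P$, and $F_2$ the product over the other points of $S$ in the disc. Put $l:=a\,\#C_P$. The polynomial $x^{-dl}F_1\in R[U]$ is monic and congruent to $U^l$ modulo $x$, so $R[U]/(x^{-dl}F_1)$ is a local ring. For $Q\notin C_P$, the element $x^{-d(P,Q)}(t-t_Q)$ of $R[U]$ is a unit in this ring. Hence $x^{dl-av_P}F_2$ has an inverse there, represented by some $Y\in R[U]$ of degree less than $l$. Put
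\[
G:=x^{dl}\,Y\big((t-t_P)/x^d\big)\,F_2\in R[t],
\]
and $G:=0$ on the other discs. Then $F_2$ divides $G$. Also $F_1$ divides $G-x^{av_P}$ over $R[1/x]$, and hence over $R$, because $F_1$ is monic. So $dG$ is divisible by $\Pi^{a-1}$, and $\lambda(dG)=\sum_Qn_QG(t_Q)=m_Px^{av_P}$.

(4) For $Q=P,P'$, write $(t-t_Q)^p=\phi(t-t_Q)+pA$ with $A\in R[t]$. Then
\[
\delta\big(\log(1-t_Q/t)\big)=\sum_{j\geq1}(-1)^{j-1}\frac{p^{j-1}}{j}\Big(\frac{A}{\phi(t-t_Q)}\Big)^j .
\]
The terms with $j\leq2$ are killed by $\phi(\Pi)^2$, and the others are divisible by $p$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
Suppose that $D$ has finite order. The $p$-adic logarithm of the Jacobian is a homomorphism, and within a residue disc it is computed by termwise integration \cite{Co1}. Hence
\begin{equation}\label{torsion}
\sum_{P\in S}n_P\int_0^{t(P)}\omega=0\qquad\text{for all }\omega\in V .
\end{equation}
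In particular, $\lambda(\omega)$ vanishes at $x=\varpi$ for all $\omega\in V\otimes R$. Put
\[
\mu:=\sum_{P\text{ shallow}}m_P\lambda_P,\qquad b:=\max_{P\text{ shallow}}|m_P|,\qquad b':=\max_{P\text{ deep}}|m_P|\,|\varpi|^{v_P},
\]
where an empty maximum is $0$.

\medskip
\emph{Step 1. The deep points are controlled by the shallow ones.} We claim that
\begin{equation}\label{deep}
b'\leq\max\big(b,\|[\mu]\|\big).
\end{equation}
We may assume $b'>0$. Let $P$ be a deep point attaining $b'$, and take $G$ from Lemma \ref{estimates} (3) with $a=1$. By (\ref{jets}), there is $\omega\in V\otimes R$ with $\omega\equiv dG\pmod{\Pi^M}$. Then
\[
m_Px^{v_P}=\lambda(\omega)+\mu(dG)-\mu(\omega)+\sum_{Q\text{ deep}}m_Q\lambda_Q(dG-\omega).
\]
Evaluate at $x=\varpi$. The left side has absolute value $b'$. On the right, the first term vanishes. The second is bounded by $b$, since $\lambda_Q(dG)\in R$, and the third by $\|[\mu]\|$. The last has absolute value less than $b'$, by Lemma \ref{estimates} (2). This proves (\ref{deep}).

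If $b=0$, then $\mu=0$ and $b'=0$, so $D=0$ by (\ref{edges}). Thus $b>0$. Divide $D$ by the greatest common divisor of the shallow $m_P$. The deep $m_P$ may become non-integral, but (\ref{torsion}) and (\ref{deep}) are preserved. Now $b=1$, and $\mu=\log w$ with $w\in1+x\cP[[x]]$.

Write $[\mu]=\sum\nu_jx^j$, and let $B:=\max(1,|\nu_1|,\dots,|\nu_{e-1}|)$, which is a power of $p$. Applying Lemma \ref{growth} to $w^{pB},w^{p^2B},\dots$ in turn, we find that $|\nu_j|\leq p^iB$ for $j<p^ie$. Since $i-p^{i-1}/2\leq1$ for all integers $i\geq1$, we get $\|[\mu]\|\leq pB$. By (\ref{deep}), also $b'\leq pB$.

\medskip
\emph{Step 2. A Schwarz lemma.} Let $\omega\in V\otimes R$ be divisible by $\Pi^M$ in $\Omega_R$. By Step 1 and Lemma \ref{estimates} (2), we have $\|\lambda(\omega)\|\leq pB$. The series $\lambda(\omega)$ converges for $|x|<1$. Since $\omega$ is an $R$-linear combination of elements of $V$, equation (\ref{torsion}) gives
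\[
\lambda(\omega)=\sum_{P\in S}n_P\int_{t_P(\varpi)}^{t_P(x)}\omega .
\]
Each integrand is divisible by $(t-t_P(x))^M$, so $\lambda(\omega)$ vanishes to order at least $M$ at $x=\varpi$. Hence $\lambda(\omega)=E^Mg$, where $E$ is the minimal polynomial of $\varpi$ over $K$ and $g$ converges for $|x|<1$.

The Gauss norm of the Eisenstein polynomial $E$ is $p^{-1}$ at radius $|\varpi|$, and $p^{-1/2}$ at radius $\rho$. Gauss norms are multiplicative and increase with the radius. So the norm of $\lambda(\omega)$ at radius $|\varpi|$ is at most $p^{1-M/2}B$. Put
\[
n:=(M+1)e/8 .
\]
The coefficients of $\lambda(\omega)$ of index at most $n$ are then bounded by $p^{(M+1)/8+1-M/2}B\leq p^{-M/4}B$.

Choose an $R$-linear section $\iota$ of the map (\ref{jets}) for $F=\Pi^M$. The functional $\eta\mapsto\lambda(\iota(\eta\bmod\Pi^M))$ is given by an element $\kappa\in x\cP_K[[x]]$ with $\Pi^M\kappa=0$. For $\omega\in V$, we have $(\lambda-\kappa)(\omega)=\lambda(\omega-\iota\omega)$, and $\omega-\iota\omega$ is divisible by $\Pi^M$. Therefore
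\begin{equation}\label{small}
\text{the coefficients of $[\lambda-\kappa]$ of index at most $n$ have norm at most $p^{-M/4}B$.}
\end{equation}

\medskip
\emph{Step 3. Integrality.} From now on we work modulo $x^{n+1}$. Let $a\geq0$ be the least integer for which
\[
\beta:=p^{a-1}(\lambda-\kappa)
\]
has $p^{-1}[\beta]$ integral. Put $\kappa':=\kappa-\sum_{P\text{ deep}}m_P\lambda_P$, so that $\beta=p^{a-1}(\mu-\kappa')$. By Lemma \ref{estimates} (1), we have $\Pi^{M+1}\kappa'=0$.

The modulus $F:=(\Pi\,\phi(\Pi))^{M+1}$ has degree $(p+1)(M+1)r<\gamma$. It kills $\delta(\kappa')$, and $p^{-1}F\delta(\mu)$ is integral by Lemma \ref{estimates} (4). So $F\delta(\beta)$ is integral. By Proposition \ref{dwork}, $\partial\beta/\partial t$ is integral.

We claim that $a=0$. The series $\theta:=p^a\kappa'=p^a\mu-p\beta$ has integral derivative in $t$. Let $T$ be the largest norm of a coefficient of $\theta$, and suppose that $T>0$. Let $\theta_jx^j$ be the first term with $|\theta_j|=T$. Since $\Pi^{M+1}\theta=0$, the principal part of $t^{(M+1)r}\theta_j$ has norm less than $T$. So, for some $i\leq(M+1)r$, a coefficient of $t^{-i}$ in $\theta_j$ has absolute value $T$. Then $|i|\,T\leq1$, and hence $T\leq(M+1)r$.

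Since $[\mu]=p^{-a}([\theta]+p[\beta])$ and $n\geq e$, it follows that $B\leq p^a(M+1)r$. If $a\geq1$, then the minimality of $a$ and (\ref{small}) give $p^{a-2}\leq p^{-M/4}B$. By (\ref{M}), we would get
\[
B\leq p^{2-M/4}(M+1)rB<B .
\]
This proves the claim.

\medskip
\emph{Step 4. The contradiction.} Let $P$ be shallow, and take $G$ from Lemma \ref{estimates} (3) with exponent $M+1$. Then $\kappa(dG)=0$, and so
\[
p^{-1}m_Px^{(M+1)v_P}=\beta(dG)=-\frac{\partial\beta}{\partial t}(G\,dt).
\]
The right side is integral modulo $x^{n+1}$, and $(M+1)v_P\leq n$. Thus $p$ divides every shallow $m_P$. This contradicts $b=1$. \qed

\section{Proofs}\label{Proofs}

\begin{proof}[Proof of Theorem \ref{main0}]
Cuspidal divisors of degree zero are torsion by the Manin-Drinfeld theorem \cite{Dr}, so the two assertions are equivalent. Suppose that $D=\sum_in_i(P_i-Q_{i\infty})$ is principal, where $P_1,\dots,P_s\in Y_0(N)(\CC)$ are distinct and the integers $n_i$ are not all zero. For fixed $n_i$, these conditions define a locally closed subscheme of $Y_0(N)^s$ over $\QQ$. So we may assume that the $P_i$ are algebraic.

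Let $p$ be the smallest prime not dividing $N$, and let $\sigma$ be as in (\ref{ES}). The divisor
\[
D':=T_p.D-\sigma D-p\,\sigma^{-1}D
\]
is principal and has degree zero on every residue disc. The rational cusp $Q_{i\infty}$ cancels, because $T_p.Q_{i\infty}=(p+1)Q_{i\infty}$. Hence $D'$ is supported on $r\leq(p+3)s$ points, and $D'\neq0$ by Lemma \ref{tree}.

We have $2r\leq\psi(N)$ and $(p+1)(p+3)(p^2+1)\leq\frac{75}{8}p^3(p-1)$. Therefore
\[
161(p+1)r\lceil\log_2r\rceil\leq\frac{161(p+1)(p+3)}{30000\,p^3\log2}\,\psi(N)<\frac{(p-1)\psi(N)}{12(p^2+1)} .
\]
By Lemma \ref{gonality} and Theorem \ref{local}, the divisor $D'$ has infinite order. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume that no $c_i$ is zero. Write $\Phi:=\sum_ic_i\Phi_{\tau_i}=h(z)\,dq/q$. By Lemma \ref{duality}, the numbers in the theorem are the Fourier coefficients of $h$. Since the $c_i$ are real, $\Phi$ has purely imaginary periods.

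Suppose that all coefficients of $h$ are algebraic. By the $q$-expansion principle, $\Phi$ and its poles are defined over $\Qbar$. By Proposition \ref{scholl}, $\Phi$ is a linear combination of forms $du/u$, where the divisor of $u$ is supported on $Q_{i\infty}$ and the $Q_{\tau_i}$. By Theorem \ref{main0}, every such $u$ is constant. This is impossible, since $\Phi\neq0$.

So $h$ has a transcendental coefficient, and there is $\alpha\in\mathrm{Aut}(\CC/\Qbar)$ with $h_0:=h^\alpha-h\neq0$. The differential $h_0\,dz$ on $X_0(N)$ is regular at the cusps and has at most $2s$ poles. A coefficient of $h_0$ can be non-zero only if the corresponding coefficient of $h$ is transcendental. A polynomial in $q$ is bounded on $\HH$, while a non-zero function of weight $2$ for a subgroup of finite index in $\SL_2(\ZZ)$ is not. Hence $h_0$ has infinitely many non-zero coefficients. This proves the first assertion.

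Now let $N$ be prime, and suppose that only finitely many of these coefficients have index prime to $N$. Then $h_0(z+1/N)-h_0(z)$ is a polynomial in $q$, and it vanishes by the same argument. So $h_0(z)=h_1(Nz)$, where $h_1$ has weight $2$ for $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, and hence for $\SL_2(\ZZ)$. The non-zero differential $h_1\,dz$ on $X_0(1)$ is regular at the cusp, so it has a pole in $Y_0(1)$. Ramification indices above $Y_0(1)$ are at most $3$. Thus $h_0\,dz$ has at least $(N+1)/3>2s$ poles, which is a contradiction.
\end{proof}

We now state the hypothesis of Theorem \ref{main2}. For an abelian variety $A$ over $\Qbar$, let $A^\natural$ be its universal vector extension, so that $\Lie A^\natural$ is dual to $H^1_{dR}(A/\Qbar)$. Let $K_A$ be the field generated over $\Qbar$ by the periods of $H^1_{dR}(A/\Qbar)$.

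\begin{hypP}
Let $J$ be an abelian variety over $\Qbar$, and $A$ an abelian subvariety of a power of $J$. Let $u\in\Lie A^\natural_\CC$ be a logarithm of a point of $A^\natural(\Qbar)$ whose image generates a Zariski dense subgroup of $A$. Then the values of $u$ on a basis of $H^1_{dR}(A/\Qbar)$ are algebraically independent over $K_J$.
\end{hypP}

This follows from the period conjecture for the $1$-motive $J\oplus[\ZZ\to A]$, because the unipotent radical of its Mumford-Tate group has dimension $2\dim A$ \cite[Proposition 1]{An}.

\begin{proof}[Proof of Theorem \ref{main2}]
Put $J:=J_0(N)$, and let $c$ denote complex conjugation on $X_0(N)(\CC)$. Put $P_i:=Q_{\tau_i}$ and $P_{s+i}:=cP_i$. These points are algebraic. We use the rational cusp $Q_0$ as base point. The number $f(Q_0)$ is algebraic by Lemma \ref{duality}, since $(N-1)\Phi_0=d\log(\Delta(Nz)/\Delta(z))$.

Write $df=\eta+\overline\omega$, where $\eta$ is of the second kind and $\omega=\xi_0(f)\,dz/(2i)$. The form $\omega':=c^*\overline\omega$ is holomorphic. Along conjugate paths, we have
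\[
f(\tau_i)=f(Q_0)+\int_{Q_0}^{P_i}\eta+\int_{Q_0}^{P_{s+i}}\omega' .
\]
The principal part of $\eta$ is algebraic. Given this principal part, the vanishing of the periods of $df$ is a linear system over $K_J$ which determines $\eta$ and $\omega'$ uniquely. So both are defined over $K_J$.

Let $z:=(P_i-Q_0)_{i\leq2s}\in J^{2s}(\Qbar)$. Choose $l\geq1$ such that the Zariski closure $A$ of the group generated by $lz$ is connected. Let $u$ be a logarithm of an algebraic lift of $lz$ to $A^\natural$, and let $\pi_i:A\to J$ be the projections. An integral of an algebraic differential of the second kind between algebraic points equals the value of such a logarithm on its class, up to periods and algebraic numbers (see \cite{HW}). Hence
\[
l\,f(\tau_i)-u(\theta_i)\in K_J,\qquad\text{where }\theta_i:=\pi_i^*[\eta]+\pi_{s+i}^*[\omega']\in H^1_{dR}(A/\Qbar)\otimes K_J .
\]
By Hypothesis (P), it suffices to show that $\theta_1,\dots,\theta_s$ are linearly independent.

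Suppose that $\sum_i\overline{a_i}\,\theta_i=0$, with $a_i\in\CC$ not all zero. Since $[\eta]=-[\overline\omega]$, the component of Hodge type $(0,1)$ gives $\sum_ia_i\pi_i^*\omega=0$. Because $N$ is prime, $\mathrm{End}(J_{\Qbar})\otimes\QQ$ is the Hecke algebra $\TT$ \cite{Ri}, which is commutative. Every abelian subvariety of $J^{2s}$ is the image of a matrix over $\TT$, so $A$ is stable under the diagonal action of $\TT$. The assumption on $\xi_0(f)$ says that $\omega$ generates $H^0(J_\CC,\Omega^1)$ over $\TT\otimes\CC$. Therefore $\sum_ia_i\pi_i^*$ vanishes on all of $H^0(J_\CC,\Omega^1)$.

Now $A$ is a direct factor of $J^{2s}$ up to isogeny, and $\TT\otimes\CC$ acts faithfully on $H^0(J_\CC,\Omega^1)$. It follows that $\sum_ia_i\pi_i=0$ in $\Hom(A,J)\otimes\CC$. So $\pi_1,\dots,\pi_s$ are linearly dependent over $\ZZ$. Evaluating at $lz$, we get a non-trivial relation among the classes $P_i-Q_0$ with $i\leq s$. Since $Q_0-Q_{i\infty}$ is torsion, this contradicts Theorem \ref{main0}.
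\end{proof}

\end{document}
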